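\documentclass{article}

\usepackage{amsmath,amssymb,amsthm,bm}

\newtheorem{theorem}{{\sc Theorem}}[section]
\newtheorem{lemma}[theorem]{{\sc Lemma}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Lam}{\mathrm{Lam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Be}{\bm{e}}
\newcommand{\Bn}{\bm{n}}
\newcommand{\Bk}{\bm{k}}
\newcommand{\Bd}{\bm{d}}
\newcommand{\Ba}{\bm{a}}

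\title{The lamination closure of a generic elastic crystal is not stable under homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A polycrystal is a composite made of rotated copies of one crystal. The effective tensors of all polycrystals form the G-closure of the crystal, and those obtained by repeated layering form its lamination closure. We prove that in 3D elasticity these two sets are different for every crystal outside a closed set of measure zero. No assumption is made on the strength of the anisotropy. The polycrystal that laminates cannot approach, whatever orientations they use, is a checkerboard with four grains per period. The obstruction is an exact implication: in a laminate of these grains, equality in two Voigt bounds forces equality in a Reuss bound. The construction is explicit for an open set of hexagonal crystals. When the distribution of orientations is prescribed, we show that laminates also fail for every anisotropic cubic crystal, for a generic crystal of each of the other anisotropic symmetry classes, and for every biaxial conducting crystal.
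\end{abstract}

\section{Introduction}
\label{sec:intro}

One of the oldest problems in the theory of composites asks what elastic moduli can be obtained by assembling grains of a given crystal. The classical restrictions are the bounds of Voigt and Reuss \cite{hill52}. The main tool for showing that a bound is optimal is lamination, since the effective tensor of a laminate of any rank can be computed algebraically. For polycrystals this tool has been very successful. Laminates reproduce the conductivity of every planar polycrystal \cite{clmi94}, and all pairs of bulk and shear moduli of isotropic planar polycrystals of an orthotropic crystal \cite{acgmr96}. In 3D, hierarchical constructions attain the bounds on the bulk modulus \cite{avmi89} and on the conductivity \cite{aclm88,nemi91} of isotropic polycrystals, and they give the best published inner bound on the G-closure of a conducting crystal \cite{anp25}. It is natural to ask whether laminates produce every effective tensor of a polycrystal. Questions of this kind are discussed in \cite{mlt,milt20}, and for planar elastic polycrystals in \cite{milt25}.

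For arbitrary collections of materials the answer is negative. Milton \cite[Section~31.9]{mlt} turned the example of \v{S}ver\'ak \cite{sver92} into an elastic composite of seven phases that no laminate can mimic. Grabovsky \cite{grab12}, using the theory of exact relations \cite{gms00}, found a rotationally invariant set that is stable under lamination but not under homogenization. It consists of planar materials with four coupled fields, and it later led to a new rank-one convex function that is not quasiconvex \cite{grab18}. Grabovsky conjectured that there are no such examples among the rotationally invariant exact relations in 3D. More recently Cao, and then Bogdan, obtained planar examples with two phases and several coupled potentials (see \cite{bogd1}). Bogdan \cite{bogd2} also found a two-phase conductivity function in 3D that laminates do not approximate. In these results the materials are chosen to suit the proof. The polycrystal problem offers no such freedom. The crystal is given, and the competing laminates may use all of its rotations.

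In this paper we show that for elastic polycrystals the failure of lamination is the rule. For an open set of crystals of full measure, described explicitly in Definition~\ref{def:gen}, the lamination closure is strictly smaller than the G-closure (Theorem~\ref{th:main}). Thus almost every elasticity tensor generates an $SO(3)$-invariant set that is stable under lamination but not under homogenization. For each of these crystals there is also a problem of maximal stiffness in which laminates stay a fixed distance from the optimum (Corollary~\ref{cor:design}). In Section~\ref{sec:hex} we carry out the construction in closed form for hexagonal crystals. In Section~\ref{sec:tex} we prescribe the texture, which plays the role of the volume fractions, and extend the conclusion to all anisotropic cubic crystals and all biaxial conductors.

The proof uses four orientations that differ by half-turns about three orthogonal axes. We choose them so that they are the only orientations maximizing the sum of the energies of two given strains. A polycrystal that attains this maximum must consist of these four grains, and both strains must be uniform in it. A checkerboard satisfies these conditions, and so do many laminates. In all such laminates, however, a certain stress is uniform as well, while in the checkerboard it is not. Like the example in \cite{grab12}, this is an identity that holds for laminates only. It lives on a face of the G-closure rather than on an invariant manifold, so it has no bearing on Grabovsky's conjecture. A cell of four rectangles was used against laminates in \cite{bogd1}, where the obstruction is an inequality between the coefficients of the weak contrast expansion. Our identity is a different one and requires no expansion. The argument of Section~\ref{sec:tex} is built on the three waves of \v{S}ver\'ak and Milton.

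We do not decide whether laminates suffice for cubic crystals, or for conductors, when the texture is free. We also make no claim about isotropic effective tensors or about planar polycrystals.

\section{General theory of polycrystals and laminates}
\label{sec:theory}

Let $\CT=\Sym(\R^3)$, with the inner product $(\eps,\tau)=\tr(\eps\tau)$. A \textbf{crystal} is a symmetric positive definite operator $C$ on $\CT$. A rotation $R\in SO(3)$ acts on it by
\[
(R\cdot C)\eps=R\,C(R^T\eps R)\,R^T .
\]
We denote the orbit of $C$ by $\CO(C)$. All of its elements have the same smallest eigenvalue $\alpha$ and the same largest eigenvalue $\beta$.

For a unit vector $\Bn$ let $P_{\Bn}=I-\Bn\otimes\Bn$ and
\[
\Delta(\Bn)\tau=P_{\Bn}\tau P_{\Bn},\qquad \Gamma(\Bn)\tau=\tau-P_{\Bn}\tau P_{\Bn}.
\]
These are complementary orthogonal projections on $\CT$. The range of $\Gamma(\Bn)$ consists of the strains $\Ba\otimes\Bn+\Bn\otimes\Ba$, and the range of $\Delta(\Bn)$ consists of the stresses with $\tau\Bn=0$. In particular,
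\begin{equation}
\label{traction}
|\Gamma(\Bn)\tau|\ge|\tau\Bn|,\qquad \Gamma(\Bn)\tau=0\ \Longleftrightarrow\ \tau\Bn=0 .
\end{equation}

\subsection{Geometries and effective tensors}

We treat periodic composites and laminates in the same Hilbert space framework, as in \cite[Section~12.7]{mlt} and \cite[Section~2]{bogd1}. In both cases there is a probability space $\Omega$. We write $\av{f}$ for the mean of a function on $\Omega$ and $\|f\|$ for its $L^2$ norm.

In the \textbf{periodic geometry} $\Omega=\R^3/\mathbb{Z}^3$. We let $\Gamma$ and $\Delta$ be the Fourier multipliers on $L^2(\Omega;\CT)$ with symbols $\Gamma(\Bk/|\Bk|)$ and $\Delta(\Bk/|\Bk|)$ for $\Bk\ne0$, and zero for $\Bk=0$.

A \textbf{laminate geometry} consists of a finite probability space $\Omega$, partitions $\CF_0,\dots,\CF_N$ of $\Omega$, and unit vector fields $\Bn_1,\dots,\Bn_N$. Here $\CF_0=\{\Omega\}$, the partition $\CF_k$ divides each cell of $\CF_{k-1}$ into at most two parts, and $\CF_N$ consists of single points. The field $\Bn_k$ is constant on each cell of $\CF_{k-1}$. It is the normal to the layers into which that cell is divided. For a function $f$ on $\Omega$ let $f_k$ be its conditional mean with respect to $\CF_k$, and let $d_kf=f_k-f_{k-1}$. The operators $d_k$ are mutually orthogonal projections, and $d_k$ commutes with multiplication by any function that is constant on the cells of $\CF_{k-1}$. We set
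\[
\Gamma f=\sum_{k=1}^N\Gamma(\Bn_k)d_kf,\qquad \Delta f=\sum_{k=1}^N\Delta(\Bn_k)d_kf,
\]
so that
\begin{equation}
\label{pyth}
\|\Gamma f\|^2=\sum_k\|\Gamma(\Bn_k)d_kf\|^2,\qquad \|\Delta f\|^2=\sum_k\|\Delta(\Bn_k)d_kf\|^2 .
\end{equation}

In either geometry $\Gamma$ and $\Delta$ are orthogonal projections onto subspaces $\CE$ and $\CJ$, and $L^2(\Omega;\CT)=\CT\oplus\CE\oplus\CJ$. A \textbf{polycrystal} is a geometry together with a measurable map $L:\Omega\to\CO(C)$. We call it a \textbf{laminate} if the geometry is of the second kind. Its effective tensor $L^*$ is defined by either of the equivalent variational principles
\begin{align}
(L^*\eps,\eps)&=\min_{e\in\CE}\av{(L(\eps+e),\eps+e)},\label{primal}\\
((L^*)^{-1}\sigma,\sigma)&=\min_{j\in\CJ}\av{(L^{-1}(\sigma+j),\sigma+j)}.\label{dual}
\end{align}
For a laminate with $N=1$, formula (\ref{primal}) is the usual definition of the effective tensor of a simple laminate. For general $N$, minimizing successively over $d_Ne,\dots,d_1e$ shows that $L^*$ is obtained by iterating the simple lamination formula \cite[Chapter~9]{mlt}. Every laminate of finite rank arises in this way.

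\begin{definition}
\label{def:closures}
The \textbf{G-closure} $G(C)$ is the closure of the set of effective tensors of periodic polycrystals made of $C$. The \textbf{lamination closure} $\Lam(C)$ is the closure of the set of effective tensors of laminates made of $C$.
\end{definition}

Thus $\Lam(C)$ is the smallest closed set that contains $\CO(C)$ and is stable under lamination. Both sets are compact and $SO(3)$-invariant. It is classical that $\Lam(C)\subset G(C)$ \cite{mlt}. Hence $\Lam(C)$ can be stable under homogenization only if it equals $G(C)$.

\subsection{The Voigt and Reuss bounds}

The choices $e=0$ in (\ref{primal}) and $j=0$ in (\ref{dual}) give the Voigt and Reuss bounds. The following standard estimates measure how far a polycrystal is from attaining them.

\begin{lemma}
\label{lem:VR}
For every polycrystal and all $\eps,\sigma\in\CT$,
\begin{gather}
\beta^{-1}\|\Gamma(L\eps)\|^2\le(\av{L}\eps,\eps)-(L^*\eps,\eps)\le\alpha^{-1}\|\Gamma(L\eps)\|^2,\label{voigt}\\
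\alpha\|\Delta(L^{-1}\sigma)\|^2\le(\av{L^{-1}}\sigma,\sigma)-((L^*)^{-1}\sigma,\sigma)\le\beta\|\Delta(L^{-1}\sigma)\|^2.\label{reuss}
\end{gather}
\end{lemma}

\begin{proof}
By (\ref{primal}) the middle term of (\ref{voigt}) equals
\[
\max_{e\in\CE}\bigl\{-2\av{(\Gamma(L\eps),e)}-\av{(Le,e)}\bigr\}.
\]
Now use $\alpha\|e\|^2\le\av{(Le,e)}\le\beta\|e\|^2$ and maximize. The same argument applied to (\ref{dual}) gives (\ref{reuss}).
\end{proof}

\section{Case study: The product of two shear waves}
\label{sec:product}

Let $\Be_1,\Be_2,\Be_3$ be the standard basis of $\R^3$, and let
\[
S_1=\Be_2\otimes\Be_3+\Be_3\otimes\Be_2,\quad
S_2=\Be_3\otimes\Be_1+\Be_1\otimes\Be_3,\quad
S_3=\Be_1\otimes\Be_2+\Be_2\otimes\Be_1 .
\]
For scalar functions $\phi$ and $\psi$, the stress $\phi S_1$ is in equilibrium when $\phi$ varies only in the direction $\Be_1$, and $\psi S_2$ is in equilibrium when $\psi$ varies only in the direction $\Be_2$. The strain $S_3$ is compatible with layers normal to either of these directions. In a laminate the two oscillations take place on separate scales, and so we expect $\phi\psi S_3$ to be a compatible strain. We need this statement in a form that is uniform in the rank.

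\begin{lemma}
\label{lem:product}
In a laminate geometry let $\phi,\psi:\Omega\to[-1,1]$ and
\[
\eta=\|\Gamma(\phi S_1)\|+\|\Gamma(\psi S_2)\|.
\]
Then
\begin{equation}
\label{product}
\|\Delta(\phi\psi S_3)\|\le2\eta+2\sqrt{6\eta}.
\end{equation}
\end{lemma}

\begin{proof}
Let $u_k=|P_{\Bn_k}\Be_1|$ and $v_k=|P_{\Bn_k}\Be_2|$. Then $u_k,v_k\le1$ and
\[
|S_1\Bn_k|=u_k,\qquad |S_2\Bn_k|=v_k,\qquad |\Delta(\Bn_k)S_3|\le2u_kv_k .
\]
Also $u_k^2+v_k^2=2-(\Bn_k\cdot\Be_1)^2-(\Bn_k\cdot\Be_2)^2\ge1$, so that $u_k+v_k\ge1$. Define
\[
U^2=\sum_k\|u_kd_k\phi\|^2,\qquad V^2=\sum_k\|v_kd_k\psi\|^2,\qquad [f]^2=\sum_k\|u_kv_kd_kf\|^2 .
\]
The expression $[f]$ is a seminorm that vanishes on constants and satisfies $[f]\le\|f\|$. By (\ref{traction}) and (\ref{pyth}),
\[
U+V\le\eta,\qquad \|\Delta(\phi\psi S_3)\|\le2[\phi\psi].
\]

We expand the product as
\[
\phi\psi=\phi_0\psi_0+X+Y+Z,
\]
where
\[
X=\sum_k\psi_{k-1}d_k\phi,\qquad Y=\sum_k\phi_{k-1}d_k\psi,\qquad Z=\sum_kd_k\phi\,d_k\psi .
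\]
Since $d_kX=\psi_{k-1}d_k\phi$ and $|\psi_{k-1}|\le1$, we have $[X]\le U$. In the same way $[Y]\le V$.

It remains to estimate $Z$. Let $w_k=|d_k\phi\,d_k\psi|\le4$. From $u_k+v_k\ge1$ and the Cauchy--Schwarz inequality we obtain
\[
\sum_k\av{w_k}\le\sum_k\av{(u_k+v_k)w_k}\le U\|\psi\|+V\|\phi\|\le\eta .
\]
We pass from this $L^1$ bound to an $L^2$ bound by the usual energy argument for martingales. The increments with $l>k$ are orthogonal on each cell of $\CF_k$. Hence the mean of
\[
\sum_{l>k}w_l\le\frac12\sum_{l>k}\bigl((d_l\phi)^2+(d_l\psi)^2\bigr)
\]
over such a cell is at most the mean of $(\phi^2+\psi^2)/2$, which is at most $1$. Since $w_k$ is constant on that cell,
\[
\|Z\|^2\le\sum_k\Bigl\langle w_k\Bigl(w_k+2\sum_{l>k}w_l\Bigr)\Bigr\rangle\le6\sum_k\av{w_k}\le6\eta .
\]
Thus $[\phi\psi]\le\eta+\sqrt{6\eta}$.
\end{proof}

In the periodic geometry nothing like (\ref{product}) is true. Let $h$ be the $1$-periodic function equal to $1$ on $[0,1/2)$ and to $-1$ on $[1/2,1)$. Since $S_1\Be_1=S_2\Be_2=0$,
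\begin{equation}
\label{cb1}
\Gamma(h(x_1)S_1)=\Gamma(h(x_2)S_2)=0 .
\end{equation}
On the other hand, the Fourier coefficients of $h(x_1)h(x_2)$ at the four points $\Bk=(\pm1,\pm1,0)$ have modulus $4/\pi^2$, and $|\Delta(\Bk/|\Bk|)S_3|=1$ at these points. Therefore
\begin{equation}
\label{cb2}
\|\Delta(h(x_1)h(x_2)S_3)\|\ge8/\pi^2 .
\end{equation}

\section{Polycrystals with four orientations}
\label{sec:four}

\subsection{The coupling between extension and shear}

Let $\CD\subset\CT$ be the space of diagonal matrices. For $\eps\in\CD$ we write
\[
C\eps=(C\eps)_{\CD}+\gamma_1(\eps)S_1+\gamma_2(\eps)S_2+\gamma_3(\eps)S_3,
\]
where $(C\eps)_{\CD}\in\CD$. The linear functionals $\gamma_j$ on $\CD$ give the shear stresses caused by extensions along the coordinate axes.

\begin{definition}
\label{def:coupled}
We call $C$ \textbf{fully coupled} if $\gamma_1,\gamma_2,\gamma_3$ are linearly independent.
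\end{definition}

This property depends on the position of the crystal relative to the axes. Let $H$ be the group of the four diagonal rotations
\[
Q=\diag(q_1,q_2,q_3),\qquad q_1,q_2=\pm1,\quad q_3=q_1q_2 .
\]
Conjugation by $Q$ fixes every element of $\CD$ and multiplies $S_j$ by $q_j$. Hence
\begin{equation}
\label{QC}
(Q\cdot C)\eps=(C\eps)_{\CD}+\sum_{j=1}^3q_j\gamma_j(\eps)S_j,\qquad((Q\cdot C)\eps,\eps)=(C\eps,\eps),\qquad\eps\in\CD .
\end{equation}

Suppose that $C$ is fully coupled. Then
\[
\CV=\{\eps\in\CD:\gamma_3(\eps)=0\}
\]
is a plane, and $(\gamma_1,\gamma_2)$ maps it onto $\R^2$. Moreover, there is a unique $\eps_0\in\CD$ for which the stress
\[
\sigma_0=C(\eps_0+S_3)
\]
is diagonal. For all $Q\in H$ it satisfies
\begin{equation}
\label{QS}
(Q\cdot C)^{-1}\sigma_0=\eps_0+q_1q_2S_3,\qquad((Q\cdot C)^{-1}\sigma_0,\sigma_0)=(C^{-1}\sigma_0,\sigma_0).
\end{equation}

\begin{definition}
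\label{def:cb}
The \textbf{checkerboard} of $C$ is the periodic polycrystal
\[
L(x)=\diag\bigl(h(x_1),\,h(x_2),\,h(x_1)h(x_2)\bigr)\cdot C .
\]
Its effective tensor is denoted by $C_\square$.
\end{definition}

\begin{lemma}
\label{lem:four}
Let $C$ be fully coupled.
\begin{itemize}
\item[(a)] We have $(C_\square\eps,\eps)=(C\eps,\eps)$ for all $\eps\in\CV$, and
\[
(C_\square^{-1}\sigma_0,\sigma_0)<(C^{-1}\sigma_0,\sigma_0).
\]
\item[(b)] Let $L_i$ be laminates made of $C$ such that $\|\dist(L_i,H\cdot C)\|\to0$ and $L_i^*\to L^*$. If $(L^*\eps,\eps)=(C\eps,\eps)$ for both elements $\eps$ of some basis of $\CV$, then
\begin{equation}
\label{relation}
((L^*)^{-1}\sigma_0,\sigma_0)=(C^{-1}\sigma_0,\sigma_0).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(a) By (\ref{QC}) and (\ref{cb1}), the checkerboard satisfies $\Gamma(L\eps)=0$ for $\eps\in\CV$. By (\ref{QS}) and (\ref{cb2}), it satisfies $\Delta(L^{-1}\sigma_0)\ne0$. Both statements now follow from Lemma~\ref{lem:VR}.

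(b) On the geometry of $L_i$ choose functions $\phi^i,\psi^i$ with values $\pm1$ such that
\[
K_i=\diag(\phi^i,\psi^i,\phi^i\psi^i)\cdot C
\]
satisfies $\|L_i-K_i\|\to0$. Let $\eps$ belong to the given basis. By (\ref{QC}) we have $(\av{L_i}\eps,\eps)\to(C\eps,\eps)$, and by hypothesis $(L_i^*\eps,\eps)$ has the same limit. Then (\ref{voigt}) gives $\|\Gamma(L_i\eps)\|\to0$, and so $\|\Gamma(K_i\eps)\|\to0$. By linearity this holds for every $\eps\in\CV$. Taking the two elements of $\CV$ at which $(\gamma_1,\gamma_2)$ equals $(1,0)$ and $(0,1)$, we get from (\ref{QC})
\[
\|\Gamma(\phi^iS_1)\|\to0,\qquad\|\Gamma(\psi^iS_2)\|\to0 .
\]
Lemma~\ref{lem:product} and (\ref{QS}) now imply
\[
\|\Delta(K_i^{-1}\sigma_0)\|=\|\Delta(\phi^i\psi^iS_3)\|\to0 .
\]
Inversion is Lipschitz on $\CO(C)$, so $\|L_i^{-1}-K_i^{-1}\|\to0$. It follows that $\|\Delta(L_i^{-1}\sigma_0)\|\to0$ and $(\av{L_i^{-1}}\sigma_0,\sigma_0)\to(C^{-1}\sigma_0,\sigma_0)$. Equality (\ref{relation}) is then a consequence of (\ref{reuss}).
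\end{proof}

\subsection{Excluding the other orientations}

Lemma~\ref{lem:four} separates the checkerboard from the laminates that use essentially the same four orientations. To deal with all laminates we need the effective tensor itself to dictate these orientations.

\begin{definition}
\label{def:exposed}
A fully coupled crystal $C$ is \textbf{exposed} if $\CV$ has a basis $\eps_1,\eps_2$ such that the function
\[
\Phi(L)=(L\eps_1,\eps_1)+(L\eps_2,\eps_2)
\]
attains its maximum over $\CO(C)$ exactly on $H\cdot C$.
\end{definition}

\begin{theorem}
\label{th:criterion}
Let $C$ be exposed. Then every $L^*\in\Lam(C)$ satisfies $\Phi(L^*)\le\Phi(C)$, and in the case of equality it satisfies (\ref{relation}). Consequently $C_\square\notin\Lam(C)$.
\end{theorem}

\begin{proof}
Let $L_i$ be laminates with $L_i^*\to L^*$. The Voigt bound gives
\[
\Phi(L_i^*)\le\av{\Phi(L_i)}\le\Phi(C),
\]
and so $\Phi(L^*)\le\Phi(C)$. Suppose that equality holds. Then $\av{\Phi(C)-\Phi(L_i)}\to0$. The function $\Phi(C)-\Phi$ is continuous and non-negative on the compact set $\CO(C)$, and it vanishes only on $H\cdot C$. Therefore $\|\dist(L_i,H\cdot C)\|\to0$. The Voigt bound and (\ref{QC}) now give $(L^*\eps_j,\eps_j)\le(C\eps_j,\eps_j)$ for $j=1,2$. The sum of these two inequalities is an equality, so each of them is an equality, and Lemma~\ref{lem:four}(b) yields (\ref{relation}). By Lemma~\ref{lem:four}(a), the tensor $C_\square$ satisfies $\Phi(C_\square)=\Phi(C)$ and violates (\ref{relation}).
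\end{proof}

\section{The lamination closure of a generic crystal}
\label{sec:generic}

The sets $G(C)$ and $\Lam(C)$ depend only on the orbit of $C$. It is therefore enough to find one exposed element of the orbit. We look for it near the position in which the stiffest eigenstrain of the crystal is diagonal.

\subsection{Generic crystals}

\begin{definition}
\label{def:gen}
A crystal is \textbf{generic} if it has the following properties.
\begin{itemize}
\item[(i)] Its largest eigenvalue $\beta$ is simple.
\item[(ii)] The corresponding unit eigenstrain $E\in\CT$ has three distinct eigenvalues, and $\tr E\ne0$.
\item[(iii)] The crystal can be rotated so that $E$ is diagonal, $\gamma_3(I)\ne0$, and neither $\gamma_1$ nor $\gamma_2$ is a multiple of $\gamma_3$.
\end{itemize}
\end{definition}

\begin{lemma}
\label{lem:gen}
Generic crystals form an open subset of the $21$-dimensional cone of all crystals, and its complement has measure zero.
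\end{lemma}

\begin{proof}
Near a crystal satisfying (i) and (ii), the eigenstrain $E$ and its principal axes can be chosen continuously. So the set is open. It is semialgebraic by the Tarski--Seidenberg theorem, and a semialgebraic set without interior has measure zero. It remains to prove density.

We obtain (i) by a small change of the eigenvalues. We then obtain (ii) by conjugating $C$ with an orthogonal transformation of $\CT$ close to the identity. Now rotate the crystal so that $E\in\CD$. Since $CE=\beta E$, the functionals $\gamma_j$ vanish at $E$, and we may regard them as functionals on the plane $\CD/\R E$. Let $G_1,G_2,G_3\in\CD$ be small and orthogonal to $E$. Adding
\[
\sum_{j=1}^3(S_j\otimes G_j+G_j\otimes S_j)
\]
to $C$ preserves $\beta$ and $E$, and replaces $\gamma_j$ by $\gamma_j+(G_j,\cdot\,)$. In this way we obtain every nearby triple of functionals on $\CD/\R E$. The class of $I$ in this plane is non-zero by (ii). Hence (iii) holds for a dense set of such triples.
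\end{proof}

\subsection{The main theorem}

In the position described in (iii) the strain $E$ singles out the four orientations $H\cdot C$. The crystal is not fully coupled there, because all three functionals $\gamma_j$ vanish at $E$. We correct this by adding a second, small load, which turns the optimal orientation slightly.

\begin{theorem}
\label{th:main}
The orbit of every generic crystal $C$ contains an exposed crystal $C'$. Hence
\[
C'_\square\in G(C)\setminus\Lam(C).
\]
In particular, the lamination closure is not stable under homogenization for an open set of crystals of full measure.
\end{theorem}

\begin{proof}
Place $C$ as in Definition~\ref{def:gen}(iii). The kernel of $\gamma_3$ is a plane containing $E$. Choose $F$ so that $E,F$ is a basis of this plane. By (iii),
\begin{equation}
\label{nondeg}
\gamma_1(F)\ne0,\qquad\gamma_2(F)\ne0,\qquad\gamma_3(I)\ne0,
\end{equation}
and $E,F,I$ is a basis of $\CD$. For real parameters $t$ and $s$ let $F_s=F+sI$ and
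\[
\Psi_{t,s}(R)=((R\cdot C)E,E)+t\,((R\cdot C)F_s,F_s),\qquad R\in SO(3).
\]
Since $E$ and $F_s$ are diagonal, $\Psi_{t,s}(QR)=\Psi_{t,s}(R)$ for all $Q\in H$.

\emph{Step 1. The maximizers.} Let $E_R=R^TER$. Since $|E_R|=1$ and $(\beta-C)E=0$,
\[
\beta-\Psi_{0,s}(R)=((\beta-C)E_R,E_R)=((\beta-C)(E_R-E),E_R-E).
\]
By (i) this quantity is non-negative and vanishes only when $E_R=\pm E$. By (ii) the minus sign is impossible, and $E_R=E$ only for $R\in H$. If $R=\exp A$ with $A$ skew-symmetric, then $E_R-E=EA-AE+O(|A|^2)$. The matrix $EA-AE$ is orthogonal to $E$, and by (ii) it is non-zero for $A\ne0$. So $\Psi_{0,s}$, which does not depend on $s$, has exactly the four maximum points $R\in H$, and its Hessian at these points is negative definite.

By compactness and the implicit function theorem, for $(t,s)$ near $(0,0)$ all maximum points of $\Psi_{t,s}$ lie near $H$, and there is exactly one critical point near each element of $H$. In view of the invariance under $H$, the set of maximum points is therefore a single coset $HR(t,s)$, where $R(t,s)$ is smooth and $R(0,s)=I$. Let
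\[
C'=R(t,s)\cdot C,
\]
and let $\gamma_1',\gamma_2',\gamma_3'$ be the coupling functionals of $C'$.

\emph{Step 2. The choice of $s$.} The function $(t,s)\mapsto\gamma_3'(F_s)$ is smooth, and at $t=0$ it equals $s\gamma_3(I)$. By (\ref{nondeg}) there is a smooth function $s(t)$ with $s(0)=0$ along which
\begin{equation}
\label{g3F}
\gamma_3'(F_s)=0 .
\end{equation}
From now on $t>0$ is small and $s=s(t)$.

\emph{Step 3. Stationarity.} Let $(j,k,l)$ be a cyclic permutation of $(1,2,3)$. Put $A_j=\Be_k\otimes\Be_l-\Be_l\otimes\Be_k$ and $\delta_j(\eps)=\eps_{kk}-\eps_{ll}$. For $\eps\in\CD$ we have $\eps A_j-A_j\eps=\delta_j(\eps)S_j$, and so
\[
\frac{d}{d\theta}\Big|_{\theta=0}\bigl((e^{\theta A_j}\cdot C')\eps,\eps\bigr)=2\delta_j(\eps)(C'\eps,S_j)=4\delta_j(\eps)\gamma_j'(\eps).
\]
Since $R(t,s)$ is a critical point of $\Psi_{t,s}$,
\[
\delta_j(E)\gamma_j'(E)+t\,\delta_j(F_s)\gamma_j'(F_s)=0,\qquad j=1,2,3 .
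\]
Here $\delta_j(E)\ne0$ by (ii), and $\delta_j(F_s)=\delta_j(F)$. Thus
\begin{equation}
\label{torque}
\gamma_j'(E)=-t\,r_j\,\gamma_j'(F_s),\qquad r_j=\frac{\delta_j(F)}{\delta_j(E)} .
\end{equation}
We note that $r_1\ne r_2$. Otherwise $\delta_1$ and $\delta_2$ would both vanish at $F-r_1E$, so this matrix would be a multiple of $I$. That is impossible, since $E,F,I$ is a basis.

\emph{Step 4. The crystal $C'$ is exposed.} By (\ref{g3F}) and (\ref{torque}), the matrix of the values of $\gamma_1',\gamma_2',\gamma_3'$ on the basis $E,F_s,I$ is
\[
\begin{bmatrix}
-t\,r_1\gamma_1'(F_s)&\gamma_1'(F_s)&\gamma_1'(I)\\
-t\,r_2\gamma_2'(F_s)&\gamma_2'(F_s)&\gamma_2'(I)\\
0&0&\gamma_3'(I)
\end{bmatrix}.
\]
Its determinant is
\[
t\,(r_2-r_1)\,\gamma_1'(F_s)\,\gamma_2'(F_s)\,\gamma_3'(I).
\]
As $t\to0$, the last three factors tend to the non-zero numbers in (\ref{nondeg}). So $C'$ is fully coupled for small $t>0$. The last row shows that $\eps_1=E$, $\eps_2=\sqrt t\,F_s$ is a basis of the kernel of $\gamma_3'$. For this basis $\Phi(R\cdot C)=\Psi_{t,s}(R)$. By Step 1 the maximum of $\Phi$ over the orbit is attained exactly on $H\cdot C'$. Thus $C'$ is exposed. The remaining statements follow from Theorem~\ref{th:criterion} and Lemma~\ref{lem:gen}.
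\end{proof}

The gap between the two closures can be seen by a functional that increases with the stiffness of the polycrystal.

\begin{corollary}
\label{cor:design}
For every generic crystal $C$ there are strains $\eps,\eps'$ and a stress $\sigma$ such that
\[
J(L)=(L\eps,\eps)+(L\eps',\eps')-(L^{-1}\sigma,\sigma)
\]
satisfies $\displaystyle\max_{\Lam(C)}J<\max_{G(C)}J$.
\end{corollary}

\begin{proof}
By Theorem~\ref{th:main} we may assume that $C$ is exposed. Let
\[
J_M(L)=M(\Phi(L)-\Phi(C))-(L^{-1}\sigma_0,\sigma_0).
\]
By Theorem~\ref{th:criterion} and compactness, the maximum of $J_M$ over $\Lam(C)$ tends to $-(C^{-1}\sigma_0,\sigma_0)$ as $M\to\infty$. By Lemma~\ref{lem:four}(a), the number $J_M(C_\square)$ does not depend on $M$ and is strictly larger than this limit. Take $M$ large, $\eps=\sqrt M\eps_1$, $\eps'=\sqrt M\eps_2$ and $\sigma=\sigma_0$.
\end{proof}

\section{An explicit example: Hexagonal crystals}
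\label{sec:hex}

Theorem~\ref{th:criterion} applies to many symmetric crystals as well. A hexagonal, or transversely isotropic, crystal with unit axis $\Bd$ has the energy
\[
(C\eps,\eps)=\lambda(\tr\eps)^2+2\mu|\eps|^2+2a(\tr\eps)(\Bd\cdot\eps\Bd)+2b|\eps\Bd|^2+g(\Bd\cdot\eps\Bd)^2 .
\]
Let $\kappa=3a+2b+g$. In terms of the conventional elastic constants,
\[
b=2(c_{44}-c_{66}),\qquad g=c_{11}+c_{33}-2c_{13}-4c_{44},\qquad\kappa=c_{33}+c_{13}-c_{11}-c_{12}.
\]

\begin{theorem}
\label{th:hex}
Let $C$ be a hexagonal crystal with $b\kappa\ne0$ and axis $\Bd=(1,1,1)/\sqrt3$. Then $C$ is fully coupled. If in addition $g<0$, then $C$ is exposed, and so $C_\square\notin\Lam(C)$.
\end{theorem}

\begin{proof}
For $\eps\in\CD$ and $\{j,k,l\}=\{1,2,3\}$ we have
\[
(C\eps)_{kl}=d_kd_l\bigl(a\tr\eps+b(\eps_{kk}+\eps_{ll})+g\,\Bd\cdot\eps\Bd\bigr).
\]
For our choice of the axis this gives
\[
9\gamma_j(\eps)=(\kappa+b)\tr\eps-3b\,\eps_{jj}.
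\]
As a map of $\R^3$ into itself, $3(\gamma_1,\gamma_2,\gamma_3)$ has the eigenvalues $\kappa,-b,-b$. So $C$ is fully coupled. The strains
\[
\eps_j=\Be_j\otimes\Be_j+sI,\quad j=1,2,\qquad s=-\frac{\kappa+b}{3\kappa},
\]
satisfy $\gamma_i(\eps_j)=0$ for $i\ne j$ and $\gamma_j(\eps_j)=-b/3$. Hence they form a basis of $\CV$.

Now let $L\in\CO(C)$ have an arbitrary unit axis $\bm{m}$. Up to an additive constant,
\[
(L\eps_j,\eps_j)=2a(1+3s)m_j^2+2b(1+2s)m_j^2+g(s+m_j^2)^2 .
\]
The derivative of the right-hand side with respect to $m_j^2$ at $m_j^2=1/3$ equals $2(\kappa+b)/3+2s\kappa=0$. Therefore
\[
\Phi(L)=\Phi(C)+g\left(m_1^2-\frac13\right)^2+g\left(m_2^2-\frac13\right)^2 .
\]
When $g<0$ the maximum is attained exactly when $m_1^2=m_2^2=m_3^2=1/3$, that is, on $H\cdot C$.
\end{proof}

In this example the axes of the four grains of the checkerboard point along the four diagonals of a cube.

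\begin{remark}
\label{rem:open}
Suppose that $(1-t)C\le\widetilde C\le(1+t)C$. By (\ref{primal}), the same inequalities hold for the effective tensors of polycrystals of $C$ and $\widetilde C$ that have the same geometry and the same rotations. So $\dist(C_\square,\Lam(C))$ depends continuously on $C$. Theorem~\ref{th:hex} therefore also gives non-empty relatively open sets of tetragonal, trigonal, orthotropic and monoclinic crystals with $\Lam(C)\ne G(C)$.
\end{remark}

\section{Polycrystals with prescribed texture}
\label{sec:tex}

In this section we also allow conducting crystals. For them $\CT=\R^3$, $R\cdot C=RCR^T$, $\Gamma(\Bn)=\Bn\otimes\Bn$ and $\Delta(\Bn)=P_{\Bn}$. The definitions of Section~\ref{sec:theory} and Lemma~\ref{lem:VR} are otherwise unchanged. If $\Gamma(\Bn)$ is applied to a symmetric matrix $\tau$ column by column, then (\ref{traction}) remains true.

\begin{definition}
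\label{def:texture}
The \textbf{texture} of a polycrystal $L$ is its distribution, a probability measure on $\CO(C)$. We denote by $\Lam_\nu(C)$ the set of limits of effective tensors of laminates whose textures converge weakly to $\nu$.
\end{definition}

A cubic crystal responds to a hydrostatic strain with a hydrostatic stress, so it is never fully coupled. For cubic crystals and for conductors we replace the checkerboard by three crossing families of layers, following \cite{sver92} and \cite[Section~31.9]{mlt}. For $z\in\R^3$ let
\[
T(z)=z^1(S_2+S_3)+z^2(S_3+S_1)+z^3(S_1+S_2),
\]
where superscripts denote components. Let $\Bk_1=\Be_2-\Be_3$, $\Bk_2=\Be_3-\Be_1$ and $\Bk_3=\Be_1-\Be_2$. Let $\chi^j(x)$ be the indicator of the set where $\Bk_j\cdot x\in(0,1/3)$ modulo $1$. The matrix multiplying $z^j$ in $T(z)$ annihilates $\Bk_j$. Hence, in the periodic geometry,
\begin{equation}
\label{divfree}
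\Gamma\,T(\chi)=0 .
\end{equation}
The vectors $\Bk_j$ are pairwise linearly independent, and their sum is zero. Therefore
\begin{equation}
\label{moments}
\av{\chi^j}=\frac13,\qquad\av{\chi^j\chi^l}=\frac19\quad(j\ne l),\qquad\av{\chi^1\chi^2\chi^3}=0 .
\end{equation}

\begin{lemma}
\label{lem:three}
There is $\delta>0$ with the following property. In any laminate geometry, if the seven moments of $\xi:\Omega\to[0,1]^3$ listed in (\ref{moments}) are within $\delta$ of those of $\chi$, then $\|\Gamma\,T(\xi)\|\ge\delta$.
\end{lemma}

\begin{proof}
Let
\[
p(z)=|z^1z^2|+|z^2z^3|+|z^3z^1|,\qquad q(z)=-(z^1z^2+z^2z^3+z^3z^1).
\]
Suppose that $T(z)\Bn=0$ for some unit vector $\Bn$. Then
\[
\det T(z)=2(z^2+z^3)(z^3+z^1)(z^1+z^2)=0 .
\]
Up to a permutation of the components, $z=(x,y,-y)$. In this case $q(z)=y^2$ and $p(z)=2|xy|+y^2\le|z|^2/100+101\,q(z)$. By homogeneity and compactness there is a constant $K$ such that
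\begin{equation}
\label{pq}
p(z)\le\frac{|z|^2}{50}+101\,q(z)+K|T(z)\Bn|^2\qquad\text{for all }z\in\R^3,\ |\Bn|=1 .
\end{equation}

Expand $\xi_k^1\xi_k^2\xi_k^3-\xi_{k-1}^1\xi_{k-1}^2\xi_{k-1}^3$ in powers of $d_k\xi$. The linear part has mean zero. The quadratic part and the cubic part are each bounded in modulus by $p(d_k\xi)$. Hence
\[
\bigl|\av{\xi^1\xi^2\xi^3}-\av{\xi^1}\av{\xi^2}\av{\xi^3}\bigr|\le2\sum_k\av{p(d_k\xi)}.
\]
By the orthogonality of the increments,
\[
\sum_k\|d_k\xi\|^2\le\frac34,\qquad\sum_k\av{q(d_k\xi)}=\av{q(\xi)}-q(\av{\xi}).
\]
Applying (\ref{pq}) with $z=d_k\xi$ and $\Bn=\Bn_k$, and using (\ref{traction}) and (\ref{pyth}), we obtain
\[
\bigl|\av{\xi^1\xi^2\xi^3}-\av{\xi^1}\av{\xi^2}\av{\xi^3}\bigr|\le\frac3{100}+202\bigl(\av{q(\xi)}-q(\av{\xi})\bigr)+2K\|\Gamma\,T(\xi)\|^2 .
\]
Under the hypothesis on the moments, the left-hand side is $1/27+O(\delta)$ and the middle term on the right is $O(\delta)$. Since $1/27>3/100$, the lemma follows.
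\end{proof}

\begin{theorem}
\label{th:texture}
Let $C$ be one of the following:
\begin{itemize}
\item[(a)] an elastic crystal whose orbit contains a fully coupled crystal;
\item[(b)] an elastic crystal of cubic symmetry that is not isotropic;
\item[(c)] a conducting crystal with three distinct principal conductivities.
\end{itemize}
Then there is a periodic polycrystal with at most seven orientations, and with texture $\nu$, whose effective tensor does not belong to $\Lam_\nu(C)$.
\end{theorem}

\begin{proof}
In case (a) we may assume that $C$ is fully coupled, and we take its checkerboard. Convergence of the textures of $L_i$ to $\nu$ implies $\|\dist(L_i,H\cdot C)\|\to0$, so Lemma~\ref{lem:four} applies.

In the other two cases we use the axes of the crystal. In case (b) let $\eps=\diag(1,2,3)$, $\tau(L)=L\eps$ and $W(L)=(L\eps,\eps)$. In case (c) let $\tau(L)=L$ and $W(L)=\tr L$. By (\ref{voigt}), summed over the three coordinate loads in case (c), every polycrystal satisfies
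\begin{equation}
\label{defect}
\beta^{-1}\|\Gamma\tau(L)\|^2\le\av{W(L)}-W(L^*)\le\alpha^{-1}\|\Gamma\tau(L)\|^2 .
\end{equation}

For a skew-symmetric matrix $A$, the derivative of $\tau(e^{tA}\cdot C)$ at $t=0$ is
\[
(c_{11}-c_{12}-2c_{44})(A\eps-\eps A)\quad\text{in case (b)},\qquad AC-CA\quad\text{in case (c)}.
\]
In both cases this is a linear bijection of the skew-symmetric matrices onto the span of $S_1,S_2,S_3$. So for each $z\in\{0,1\}^3$ there is $A_z$ such that $C_z=e^{tA_z}\cdot C$ satisfies
\begin{equation}
\label{taylor}
|\tau(C_z)-\tau(C)-tT(z)|\le Mt^2,\qquad0<t\le1,
\end{equation}
with a constant $M$ independent of $t$. The map $T$ is injective, so the tensors $C_z$ are distinct for small $t$.

Consider the periodic polycrystal $L(x)=C_{\chi(x)}$, with texture $\nu$. It has at most seven orientations, since $\chi\ne(1,1,1)$. By (\ref{divfree}), (\ref{defect}) and (\ref{taylor}),
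\begin{equation}
\label{lower}
W(L^*)\ge\int W\,d\nu-\alpha^{-1}M^2t^4 .
\end{equation}

Now fix $t$, and let $L_i$ be laminates whose textures converge to $\nu$. Choose a continuous map $\pi:\CO(C)\to[0,1]^3$ with $\pi(C_z)=z$ for all $z$. The moments of $\pi(L_i)$ converge to those of $\chi$, and by (\ref{taylor})
\[
\lim_{i\to\infty}\|\tau(L_i)-\tau(C)-tT(\pi(L_i))\|\le Mt^2 .
\]
Lemma~\ref{lem:three} therefore gives $\liminf_i\|\Gamma\tau(L_i)\|\ge\delta t-Mt^2$. For $Mt<\delta$ we conclude from (\ref{defect}) that
\[
\limsup_{i\to\infty}W(L_i^*)\le\int W\,d\nu-\beta^{-1}(\delta t-Mt^2)^2 .
\]
If $t$ is small enough, this is strictly less than the right-hand side of (\ref{lower}).
\end{proof}

By Theorem~\ref{th:hex}, case (a) includes all hexagonal crystals with $b\kappa\ne0$. The determinant of $(\gamma_1,\gamma_2,\gamma_3)$ is a polynomial in $C$. In suitable axes, each of the linear spaces of tetragonal, trigonal, orthotropic and monoclinic tensors contains the hexagonal tensors with axis $(1,1,1)/\sqrt3$, so this polynomial does not vanish identically on any of them. Together with case (b), this shows that laminates fail to describe textured polycrystals for almost every crystal in each of the seven anisotropic symmetry classes of 3D elasticity.

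\end{document}
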